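\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rc}{\operatorname{Rc}}

\begin{document}
\title[Curvature pinching for $4$-dimensional Ricci flow]{Curvature pinching and orbifold points of $4$-dimensional Ricci flow singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ricci flow, Hamilton--Ivey estimate, tangent flow, orbifold, Ricci-flat ALE manifold, homotopy sphere.}

\begin{abstract}
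We prove that along a finite-time Ricci flow on a closed $4$-manifold, the scalar curvature bounds the full curvature pointwise, away from a bounded number of points at each time. It follows that tangent flows have finitely many orbifold points. On homology spheres and aspherical manifolds there are no exceptional points, and every singularity is modeled on a smooth shrinking soliton.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Singularity models and tangent flows}
Throughout, $(\M^4,g(t))$, $t\in[0,T)$, $T<\infty$, is a Ricci flow on a closed connected oriented manifold. A \emph{singularity model} is a complete nonflat smooth pointed limit of parabolic rescalings of the flow by factors tending to infinity. We write GRS for gradient Ricci soliton and ALE for asymptotically locally Euclidean.

Bamler \cite{B3} adds a time slice at $T$ and rescales about its points. The resulting limits are the \emph{tangent flows}. In dimension $4$ each of them is a shrinking GRS on an orbifold with isolated singular points, and the convergence is smooth away from these points. If $T$ is a singular time, then the added slice contains singular points, and their tangent flows are not Euclidean space \cite[Theorems 2.37 and 2.46]{B3}. This theory does not say how many orbifold points there are, or what the flow looks like inside them.

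\subsection{Curvature pinching in dimensions $3$ and $4$}
In dimension $3$, the estimate of Hamilton \cite{H95} and Ivey \cite{Iv} gives
\begin{equation}\label{HI}
|\Rm|\le C(R+C)\quad\text{on }\M\times[0,T).
\end{equation}
Perelman \cite{P1} added the bounds $|\nabla R|\le CR^{3/2}$ and $|\pd_tR|\le CR^2$ where $R$ is large. A nonflat Ricci-flat singularity model is incompatible with \eqref{HI}, and Appleton \cite{App} found noncompact $4$-dimensional flows with such a model. The question is whether this is the only obstruction to \eqref{HI} in dimension $4$, and how often it can occur.

The known results of this kind concern solitons. Munteanu and Wang \cite{MW} proved $|\Rm|\le CR$ for shrinking GRS with bounded scalar curvature. Chow, Freedman, Shin, and Zhang \cite{CFSZ} estimated the curvature of steady and shrinking GRS singularity models. Their idea is that point selection turns a failure of the estimate into Ricci-flat ALE manifolds, and that a closed $4$-manifold has no room for many disjoint copies of one. Chan, Ma, and Zhang \cite{CMZ} then proved $|\Rm|\le CR$ for steady GRS singularity models which are not Ricci flat. Bamler and Chen \cite{BC} exclude ALE limits topologically in their study of expanders.

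For general flows, Bamler and Q.\,Zhang \cite{BZ} and Simon \cite{Sim} analyzed the case of bounded scalar curvature, and a recent preprint \cite{OAI} proves that such a flow extends past $T$. Buzano and Di Matteo \cite{BD} showed that $R$ blows up at the Type I rate at Type I singular points. These results do not compare $|\Rm|$ with $R$ at an arbitrary point.

A related conjecture, going back to Hamilton, is that singularities are modeled on shrinking GRS; see \cite[Conjecture 1.1]{B3}. Bamler proved it with singular models allowed. With smooth models it is known for Type I flows \cite{Na,EMT}. By \cite{CHM,CCHZ,XZ} these include all finite-time K\"ahler--Ricci flows on compact surfaces, where orbifold points are excluded by complex geometry.

\subsection{Main results}
Let $d^*$ be the parabolic space-time distance of Fang and Li \cite{FL}, recalled in \S\ref{known}.

\begin{theorem}\label{T1}
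There are constants $N$ and $C$, depending on the flow, such that for each $t\in[T/2,T)$ there is a set $P_t\subset\M\times\{t\}$ of at most $N$ points with
\[
|\Rm|(z)\le C\big(R(z)+C+d^*(z,P_t)^{-2}\big)\quad\text{for all }z\in\M\times\{t\}.
\]
Moreover, \eqref{HI} holds if and only if no singularity model is a Ricci-flat ALE manifold.
\end{theorem}

The last term is zero if $P_t$ is empty. The number $N$ is given in \eqref{defN}; it depends only on the homology of $\M$ and the noncollapsing constant.

We say that $\M$ \emph{has no intersections} if, for some covering space $\M'$ of $\M$, the intersection form on $H_2(\M';\KK)$ vanishes for every field $\KK$. This holds for integral homology spheres and whenever $\pi_2(\M)=0$. Examples are homotopy spheres, $S^1\times S^3$, aspherical manifolds, and connected sums of these.

\begin{theorem}\label{T2}
If $\M$ has no intersections, then on $\M\times[0,T)$ we have
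\[
|\Rm|\le C(R+C),\qquad|\nabla\Rm|\le C(R+C)^{3/2},\qquad|\pd_tR|\le C(R+C)^2 .
\]
\end{theorem}

\begin{theorem}\label{T3}
Every tangent flow has at most $N$ orbifold points. If $\M$ has no intersections, then every tangent flow at a singular point is a smooth complete nonflat shrinking GRS.
\end{theorem}

Thus Hamilton's conjecture holds with smooth models for every initial metric on a homotopy $4$-sphere. We also obtain \cite[Theorem 1]{CFSZ} without the soliton equation.

\begin{corollary}\label{C4}
If a time slice of a $4$-dimensional singularity model has bounded scalar curvature, then it has bounded curvature.
\end{corollary}

We follow the strategy of \cite{CFSZ}. There, the soliton identities keep $R$ small wherever point selection leads. On a general flow, the limit at points where $R$ is relatively small may be a flat cone $\RR^4/\Gamma$, whose vertex could hide a much smaller region with large scalar curvature. Our main step, Proposition \ref{main}, shows that a smooth Ricci-flat ALE limit can nevertheless be found there. For steady GRS asymptotic to a flat cone, compare \cite{BCDMZ}.

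Section \ref{S2} proves the results above, assuming a bound on the number of disjoint ALE manifolds in $\M$. That bound is proved in Section \ref{S3}.

\section{Curvature estimates for singular solutions}\label{S2}

\subsection{Heat kernel estimates and limits}\label{known}
Constants $c,C>0$ depend only on the flow unless we say otherwise. All arguments take place at times near $T$ and at scales below a small constant $r_0$. For $z=(x,t)$ we write $t(z)=t$. The \emph{curvature radius} $\rho(z)$ is the supremum of all $r\le r_0$ such that $|\Rm|\le r^{-2}$ on $B_t(x,r)\times([t-r^2,t+r^2]\cap[0,T))$.

Let $\nu_{z;s}$, $s\le t(z)$, be the conjugate heat kernel measures based at $z$, and let $\N_z(\tau)$ be the pointed Nash entropy. A \emph{supersolution} is a smooth function with $(\pd_t-\Delta)u\ge0$. It satisfies $u(z)\ge\int u\,d\nu_{z;s}$. The scalar curvature is a supersolution, and $R\ge-C$.

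Let $W_1^s$ be the Wasserstein distance of $g(s)$. Along two conjugate heat flows it is nondecreasing in $s$ \cite[Lemma 2.7]{B1}. For $w=(y,s)$ with $s\le t(z)$, put
\begin{align*}
D(z,w)&=\int_\M d_s(y,\cdot)\,d\nu_{z;s}=W_1^s(\nu_{z;s},\delta_y),\\
d^*(z,w)=d^*(w,z)&=\inf_{T/4\le\sigma\le s}\max\Big\{\sqrt{t(z)-\sigma},\,W_1^\sigma(\nu_{z;\sigma},\nu_{w;\sigma})\Big\}.
\end{align*}
By monotonicity both satisfy the triangle inequality. On a time slice, $d^*\le D=d_t$. We use the following known estimates.

\begin{itemize}
\item[(K1)] $\N_z(\tau)$ is nonincreasing in $\tau$ and lies in $[-Y,0]$ for a constant $Y$. There is $\kappa>0$ such that a ball of radius $r$ on which $R\le r^{-2}$ has volume at least $\kappa r^4$ \cite{P1}, \cite[\S\S5, 6]{B1}.
\item[(K2)] $\iint d_s^2\,d\nu_{z;s}d\nu_{z;s}\le C(t(z)-s)$ \cite[Corollary 3.8]{B1}.
\item[(K3)] If $|t-s|\le\rho(x,t)^2/2$, then $\rho(x,s)\ge c\rho(x,t)$, and both $D$ and $d^*$ between $(x,t)$ and $(x,s)$ are at most $C|t-s|^{1/2}$ \cite[Proposition 9.5]{B1}.
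\item[(K4)] $|\N_z(\tau)-\N_w(\tau)|\le C\tau^{-1/2}d^*(z,w)$ \cite[Proposition 5.2, Corollary 5.11]{B1}.
\item[(K5)] There is $\varepsilon_0>0$ such that $\N_z(r^2)\ge-\varepsilon_0$ implies $\rho(z)\ge\varepsilon_0r$. For each $\eta>0$ there is $\delta>0$ with $\N_z(\delta\rho(z)^2)\ge-\eta$ \cite[\S10]{B1}.
\item[(K6)] If $0<u<1$ solves the heat equation for $t>s$, then $\Phi^{-1}(u(\cdot,t))$ is $(t-s)^{-1/2}$-Lipschitz, where $\Phi(a)=\int_{-\infty}^a(4\pi)^{-1/2}e^{-\xi^2/4}d\xi$ \cite[Theorem 4.1]{B1}.
\end{itemize}
By (K4) and (K5), $d^*(z,w)\le c\rho(z)$ implies $\rho(w)\ge c\rho(z)$. Hence
\begin{equation}\label{lip}
\rho(z)\le C\big(\rho(w)+d^*(z,w)\big).
\end{equation}

Given points $z_i$ and scales $r_i\to0$, consider the flows $g_i(t)=r_i^{-2}g(t(z_i)+r_i^2t)$. They satisfy $R\ge-o(1)$. We pass to subsequences freely. By \cite{B2}, these flows converge, in Bamler's $\mathbb F$-sense, to a metric flow on $(-\infty,0)$ with the following properties.
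\begin{itemize}
\item[(L1)] The regular part of each time slice is a connected Riemannian manifold of full measure whose completion is the slice. On the regular part the metrics and the conjugate heat kernels converge smoothly. The Nash entropy passes to the limit, and it is at most $-\varepsilon_0$ at singular points \cite[Theorems 2.4, 2.5, 2.10, 2.11]{B3}.
\item[(L2)] If $\iint|\Rc|^2d\nu_{z_i;t}\,dt\to0$, then the limit is the static flow on a space $X$ whose regular part $X_{\rm reg}$ is Ricci flat \cite[Theorem 2.16]{B3}.
\item[(L3)] If the regular part is Ricci flat and $\N_{z_i}(\tau)$ tends to a constant independent of $\tau$, then the limit is the static flow on $\RR^4/\Gamma$. Here $\Gamma\subset SO(4)$ acts freely on $S^3$, and the constant is $-\log|\Gamma|$ \cite[Theorems 2.18, 2.46]{B3}.
\end{itemize}
Property (L1) also holds for tangent flows \cite[\S2.3]{B3}. With (K4) and (K5) it gives the following. If $p_i$ converges to a regular point at distance $\lambda$ from a singular point of the same slice, then
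\begin{equation}\label{upper}
\limsup\rho(p_i)\le C\lambda .
\end{equation}

\subsection{Chains of regular points}

\begin{lemma}\label{reg}
For every $z$ and $r\le r_0$ there is a point $w$ with $t(w)=t(z)-r^2$, $\rho(w)\ge cr$, and $D(z,w)\le Cr$.
\end{lemma}

\begin{proof}
Otherwise take a sequence of counterexamples with $c\to0$ and $C\to\infty$. Then $r\to0$, and we rescale to $r=1$. By (L1), the time $-1$ slice of the limit has a regular point where the kernel is positive. Its approximations $w_i$ have $\rho(w_i)$ bounded below, and the unit balls about them have $\nu_{z_i;-1}$-measure bounded below. By (K2), $D(z_i,w_i)$ is bounded, a contradiction.
\end{proof}

\begin{lemma}\label{harnack}
\emph{(a)} Let $w=(y,s)$, $r\le\rho(w)/10$, $t(z)\ge s$, and $D(z,w)\le Ar$. Then
\[
\nu_{z;s-r^2}\big(B_{s-r^2}(y,r)\big)\ge c(A)>0 .
\]
\emph{(b)} In the rescaled flows $g_i$, suppose that $\rho(w_i)$ and $R(w_i)$ have positive lower bounds. If $t(v_i)\ge t(w_i)$ and $D(v_i,w_i)=O(1)$, then $\liminf R(v_i)>0$.
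\end{lemma}

\begin{proof}
The left side in (a) is a solution $u(z)$ of the heat equation with values in $[0,1]$. The curvature bound near $w$ and a local barrier give $u(w)\ge c$. By (K6), $u(\cdot,s)\ge c(A)$ on $B_s(y,2Ar)$. This ball carries at least half of $\nu_{z;s}$, which proves (a).

For (b), Shi's estimates give a fixed small $r$ such that $R$ has a positive lower bound on the ball in (a). Now use $R(v_i)\ge\int R\,d\nu_{v_i;t(w_i)-r^2}$ and $R\ge-o(1)$.
\end{proof}

\begin{lemma}\label{chain}
In the rescaled flows $g_i$, let $w_i=(y_i,s_i)$ satisfy $\rho(w_i)\ge\sigma>0$. There are $h>0$ and points $w_i^j=(y_i^j,s_i-jh)$, with $w_i^0=w_i$, such that for each fixed $j\ge0$ and large $i$:
\begin{enumerate}
\item $D(w_i,w_i^j)=O(1)$, and $\rho(w_i^j)\ge c\sqrt{jh}$ if $jh>\sigma^2/4$;
\item $\rho\ge c\sigma$ on the segment $\gamma_i^j=\{y_i^j\}\times[s_i-(j+1)h,\,s_i-jh]$;
\item the earlier endpoint of $\gamma_i^j$ is at Riemannian distance $O(1)$ from $w_i^{j+1}$.
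\end{enumerate}
\end{lemma}

\begin{proof}
Take $y_i^j=y_i$ if $jh\le\sigma^2/4$, and otherwise apply Lemma \ref{reg} to $w_i$ with $r^2=jh$. If $h/\sigma^2$ is small, (1) and (2) follow from (K3). By (K3) and the triangle inequality, $D(w_i,\cdot)$ is bounded at both points in (3). Their distance is at most the sum of these two values.
\end{proof}

\subsection{Ricci-flat limits}
We call $(z_i,r_i)$ a \emph{static sequence} if $r_i\to0$ and $r_i^2R(z_i)\to0$. After rescaling, for every $s<0$,
\[
2\int_s^0\!\int|\Rc|^2d\nu_{z_i;t}\,dt=R(z_i)-\int R\,d\nu_{z_i;s}\le o(1)
\]
uniformly in $s$, so (L2) applies. We obtain embeddings $\psi_i$ into $\M$ of sets exhausting $X_{\rm reg}$ such that $\psi_i^*g_i(t)\to g_X$ smoothly on compact subsets of $X_{\rm reg}\times(-\infty,0)$. By pseudolocality \cite[Theorem 10.3]{P1}, $\rho$ is bounded below on the images of compact subsets of $X_{\rm reg}\times(-\infty,0]$. Hence the convergence extends to $t=0$.

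Suppose that $X=\RR^4/\Gamma$ with $2\le|\Gamma|\le e^Y$. There is $C_1\ge1$, depending only on the flow, such that on each compact subset of $X_{\rm reg}\times(-\infty,0]$ and for large $i$,
\begin{equation}\label{cone}
C_1^{-1}|y|\le\rho(\psi_i(y),t)\le C_1|y| .
\end{equation}
The lower bound comes from pseudolocality and also holds if $\Gamma$ is trivial. The upper bound comes from \eqref{upper}, and near $t=0$ from (K3) and \eqref{lip}.

The next lemma says that the limit contains all nearby regular points. Compare \cite[Theorem 1.9]{FL}.

\begin{lemma}\label{seen}
Rescale along a static sequence. If $w_i=(y_i,s_i)$ satisfies $s_i\le0$, $d^*(z_i,w_i)=O(1)$, and $\liminf\rho(w_i)>0$, then along a subsequence $y_i\in\psi_i(K)$ for a compact set $K\subset X_{\rm reg}$. In particular $R(w_i)\to0$.
\end{lemma}

\begin{proof}
By (K3) we may decrease $s_i$ slightly and assume that $s_i\to s<0$.

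Suppose first that $D(z_i,w_i)=O(1)$, and fix a small $r>0$. By Lemma \ref{harnack}(a), the ball $B_{s_i-r^2}(y_i,r)$ has $\nu_{z_i}$-measure bounded below. Since $X_{\rm reg}$ has full measure in the limit, the ball contains a point $\psi_i(p_i)$ with $p_i\to p\in X_{\rm reg}$. The curvature radius there is at least $c\rho(w_i)$. If $r$ is small enough, \eqref{upper} shows that the closed ball of radius $5r$ about $p$ is a compact subset of $X_{\rm reg}$. Its image under $\psi_i$ contains $y_i$.

In general, take the chain of Lemma \ref{chain}. Since $d^*(z_i,w_i)=O(1)$, we have $D(z_i,w_i^J)=O(1)$ for a large fixed $J$. So the conclusion holds for $y_i^J$. Suppose it holds for $y_i^{j+1}$. Convergence of the kernels and (K2) give $D(z_i,w_i^{j+1})=O(1)$. By (2) and (3), the first case applies to the earlier endpoint of $\gamma_i^j$, so the conclusion holds for $y_i^j$. After $J$ steps we reach $y_i$.
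\end{proof}

For a rescaled static sequence put $\Theta=\lim_{\tau\to\infty}\lim_i\N_{z_i}(\tau)$. If $\ell_i\to\infty$ slowly enough, then $(z_i,\ell_ir_i)$ is static and its entropy tends to $\Theta$ at every scale. By (L3) its limit is a flat cone, and $e^{-\Theta}$ is an integer in $[1,e^Y]$. We call this integer the \emph{order} of the sequence.

\begin{lemma}\label{trap}
Rescale along a static sequence. If $s_i\le0$ and $d^*(z_i,(y_i,s_i))=O(1)$, and if $\rho(z_i)=O(1)$, then $d^*(z_i,(y_i,0))=O(1)$.
\end{lemma}

\begin{proof}
If not, choose $\ell_i\to\infty$ slowly and $v_i\in\{y_i\}\times[s_i,0]$ with $d^*(z_i,v_i)=\ell_i$. Since $s_i$ is bounded, (K3) forces $\rho(v_i)=O(1)$. Rescale further by $\ell_i$. Now the limit is a flat cone, $d^*(z_i,v_i)=1$, and $\rho(z_i)$, $\rho(v_i)$, and $t(v_i)$ tend to zero.

Fix a small $\lambda>0$. Lemma \ref{reg}, applied to $z_i$ and to $v_i$, gives two points at time $-\lambda^2$, within $d^*$-distance $C\lambda$ of $z_i$ and $v_i$ respectively. By \eqref{lip} both have $c\lambda\le\rho\le C\lambda$. By Lemma \ref{seen} and the lower bound in \eqref{cone}, they converge to regular points of the cone with $|y|\le C\lambda$. So their distance is at most $C\lambda$. This gives $1\le C\lambda$, a contradiction.
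\end{proof}

A static sequence is \emph{normalized} if $r_i=\rho(z_i)$, and we then denote it by $z_i$. A normalized static sequence $w_i$, indexed by a subsequence, is \emph{subordinate} to $z_i$ if
\[
t(w_i)\le t(z_i)\quad\text{and}\quad d^*(z_i,w_i)=O(\rho(z_i)).
\]
Then $\rho(w_i)=O(\rho(z_i))$ by \eqref{lip}, so the relation is transitive. By (K1) and (K4), the order of $w_i$ is at most that of $z_i$. The next lemma allows an induction on the order, as in the bubble analysis of Anderson and Cheeger \cite{AC}.

\begin{lemma}\label{tri}
Let $z_i$ be a normalized static sequence of order $m$ with limit $X$. Then one of the following holds:
\begin{enumerate}
\item $X$ is a smooth nonflat Ricci-flat ALE manifold whose group at infinity has order at most $\pi^2/(2\kappa)$;
\item $X=\RR^4/\Gamma$ with $|\Gamma|=m\ge2$;
\item some subordinate sequence has order less than $m$.
\end{enumerate}
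\end{lemma}

\begin{proof}
Suppose that $X$ is smooth. It is complete, and by (K1) all its balls satisfy $\operatorname{Vol}B_r\ge\kappa r^4$. It is not $\RR^4$, since otherwise Lemma \ref{seen} and pseudolocality would give $\rho(z_i)\to\infty$ after rescaling. So it is nonflat. A complete Ricci-flat $4$-manifold with Euclidean volume growth is ALE \cite[Corollary 8.86]{CN}, and (1) follows.

Suppose that $q\in X$ is singular. Let $q_i=(\psi_i(p_i),-1)$, where $p_i\in X_{\rm reg}$ tends to $q$ slowly. Then $d^*(z_i,q_i)=O(1)$, $\rho(q_i)\to0$, and $\N_{q_i}(\tau)\to\N_q(\tau)$. For fixed $\lambda>0$, Lemma \ref{reg} gives points $w_i$ at time $-1-\lambda^2$ with $d^*(q_i,w_i)\le C\lambda$ and $c\lambda\le\rho(w_i)\le C\lambda$. By Lemma \ref{seen}, $R(w_i)\to0$.

Letting $\lambda=\lambda_i\to0$ slowly, we obtain a subordinate sequence. By (K4) its order is $e^{-\N_q(0)}$. If (3) fails, then $\N_q(0)=-\log m$. Also $\N_q(\infty)=-\log m$ by (K4), so $\N_q$ is constant. The limit based at $q_i$ is $X\times(-\infty,-1)$ \cite[Theorem 6.40]{B2}, and (L3) gives (2).
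\end{proof}

\subsection{Flat necks}
Let $L\ge2C_1$ be an integer. A point $w=(x,t)$ is the center of an \emph{$L$-neck} if the following holds after rescaling to $\rho(w)=1$ and $t=0$. For some $\Gamma$ acting freely on $S^3$ with $2\le|\Gamma|\le e^Y$, there is an embedding $\psi$ of $A=\{L^{-1}\le|y|\le L\}/\Gamma$ into $\M$ such that $x\in\psi(A)$ and, on $A\times[-L^2,0]$, the flow is $L^{-1}$-close in $C^L$ to the flat one and \eqref{cone} holds.

The \emph{neck} itself is $\psi(A)\times[-L^2,0]$. By (K3) its $d^*$-diameter is at most $C(L)\rho(w)$.

We prove two competing estimates. The first says that a positive supersolution decays at most polynomially as we move outward through necks. Let $m_u(w)$ denote the infimum of $u(\cdot,t)$ over $B_t(x,\rho(w))$.

\begin{lemma}\label{out}
There are $L_0$ and $b\in(0,1)$, depending only on the flow, with the following property. If $w$ is the center of an $L_0$-neck and $t(w)+\rho(w)^2<T$, then there is a point $w'$ such that
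\[
d^*(w,w')\le C\rho(w),\qquad\rho(w')\ge2\rho(w),\qquad m_u(w')\ge b\,m_u(w)
\]
for every supersolution $u\ge0$.
\end{lemma}

\begin{proof}
Rescale as above and write $x=\psi(y_0)$. Choose $y'$ on the ray through $y_0$ with $|y'|=L_0$. On the radial segment from $y_0$ to $y'$ we have $\rho\ge C_1^{-2}$ at time $0$. So for a small constant $r$ its length is still bounded at time $r^2$, and $r\le\rho(x,r^2)/10$.

Put $w'=(\psi(y'),r^2)$. If $L_0$ is large, then $2\le\rho(w')\le C$ by (K3), \eqref{cone}, and \eqref{lip}. Every point $v$ of the ball defining $m_u(w')$ is at bounded distance from $(x,r^2)$. Lemma \ref{harnack}(a) gives $\nu_{v;0}(B_0(x,r))\ge b$, whence $u(v)\ge b\,m_u(w)$.
\end{proof}

Fix $\theta\in(0,1/4)$ so small that
\begin{equation}\label{theta}
2^{1/2}b^{\theta}>1 .
\end{equation}
The second estimate concerns a weighted quotient in the spirit of Hamilton's pinching function \cite{H82}. As in the elliptic decay estimates of \cite{BKN}, the gain comes from the Bianchi identity. Here it prevents the Ricci tensor from having a pole like that of the Green's function.

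\begin{lemma}\label{nomax}
There is $L_1$ with the following property. Let $w$ be the center of an $L_1$-neck, let $u>0$ be a supersolution on $\M\times[0,T)$, and put
\[
F=\rho^{1/2}\,|\Rc|\,u^{\theta-1}.
\]
If $F(w)>0$, then $F>2F(w)$ at some point of the neck.
\end{lemma}

\begin{proof}
Otherwise there are centers $w_k$ of $k$-necks and supersolutions $u_k$ with $F\le2F(w_k)$ on the necks. Normalize so that $\rho(w_k)=u_k(w_k)=1$ and $t(w_k)=0$, and set $h_k=\Rc/|\Rc|(w_k)$. Lift the necks to annuli in $\RR^4$ and write $r=|y|$. Then
\begin{equation}\label{hk}
|h_k|\le Cr^{-1/2}u_k^{1-\theta}\quad\text{on the necks},\qquad\int_\M u_k\,d\nu_{w_k;t}\le1 .
\end{equation}

\emph{Step 1: the linear limit.} We may assume that lifts of $w_k$ converge to $(y_0,0)$ with $y_0\ne0$. Let $E_{y,s}$ be the Euclidean backward heat kernel based at $(y,s)$, and let $E=E_{y_0,0}$. The lifted conjugate heat kernel of $w_k$ dominates the Dirichlet kernel of each fixed annulus. Since a point has zero capacity in $\RR^4$, its lower limit is at least $E$, locally uniformly on $U=(\RR^4\setminus0)\times(-\infty,0)$.

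By \eqref{hk}, the measures $(1+u_k)\,dy\,dt$ subconverge on $U$ to a measure $\mu$ satisfying
\begin{equation}\label{mu}
(\pd_t-\Delta)\mu\ge0,\qquad\int_{\{t\in I\}}E\,d\mu\le C|I|\quad\text{for each interval }I.
\end{equation}
The tensors $h_k$ solve the Lichnerowicz heat equation and are locally bounded in $L^1$. So they subconverge smoothly on $U$ to a symmetric tensor $h$ with
\[
\pd_th=\Delta h,\qquad\operatorname{div}h=\tfrac12\,d\operatorname{tr}h,\qquad|h|\,dy\,dt\le Cr^{-1/2}d\mu .
\]

\emph{Step 2: $h$ is smooth across $r=0$.} Let $I$ be a compact interval whose closed $\ell^2$-neighborhood $I'$ lies in $(-\infty,0)$. Test the first inequality of \eqref{mu} with $\chi\,f(r^{1/2})$. Here $\chi$ is a standard product cutoff, equal to $1$ on $B_\ell\times I$ and supported in $B_{2\ell}\times I'$. The function $f$ is convex, vanishes near $0$, and has $0\le f'\le1$. We have $\Delta f(r^{1/2})\ge\frac54f'r^{-3/2}$. Letting $f$ tend to the identity gives
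\begin{equation}\label{hardy}
\int_{B_\ell\times I}r^{-3/2}d\mu\le C\ell^{-3/2}\mu(B_{2\ell}\times I')<\infty .
\end{equation}
Thus $r^{-1}|h|$ is locally integrable on $\RR^4\times(-\infty,0)$.

Regard $G=h-\frac12(\operatorname{tr}h)g_{\RR^4}$ and $S=(\pd_t-\Delta)G$ as distributions on $\RR^4\times(-\infty,0)$. We claim that $\operatorname{div}G=0$ and $y_jS=0$ for each $j$. Both hold on $U$. Cutting off a test function at $r\sim\epsilon$ produces an error of at most $C\int_{r\le2\epsilon}r^{-1}|G|$, which tends to zero. This proves the claim. Hence $\operatorname{div}S=0$ as well, and
\[
S_{ij}=\sum_l\pd_l(y_jS_{il})-y_j(\operatorname{div}S)_i=0 .
\]
So $G$, and therefore $h$, is a smooth solution of the heat equation on $\RR^4\times(-\infty,0)$.

\emph{Step 3: $h=0$.} Take $\ell$ large and $I=[-3\ell^2,-2\ell^2]$. On $B_{2\ell}\times I'$ the kernel $E$ is comparable to $\ell^{-4}$, so $\mu(B_{2\ell}\times I')\le C\ell^6$. Using \eqref{hardy} inside $B_\ell$ and \eqref{mu} outside, we get
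\[
\frac1{|I|}\int_I\int_{\RR^4}|h|\,E\,dy\,dt\le C\ell^{-1/2}.
\]
Fix $(y,s)$ with $s<0$. On each strip $\RR^4\times[t,s)$ the function $|h|E$ is integrable, and $E_{y,s}+|\nabla E_{y,s}|$ is bounded by a multiple of $E$ outside a large ball. A spatial cutoff therefore gives $h(y,s)=\int hE_{y,s}(\cdot,t)$ for almost every $t<s$. Finally, $E_{y,s}\le C(y,s)E$ for $t\le2s$. Averaging over $I$ and letting $\ell\to\infty$ yields $h(y,s)=0$.

\emph{Step 4: the contradiction.} Let $p=(1-\theta)^{-1}>1$, and let $\phi$ be a fixed spatial cutoff, equal to $1$ near $w_k$ and supported in a small ball of the neck. On that ball, $(\pd_t-\Delta)|h_k|\le C|h_k|$ weakly. The term $-p(p-1)\phi^2|h_k|^{p-2}|\nabla|h_k||^2$ absorbs the cross term involving $\nabla\phi$, so by \eqref{hk}
\[
(\pd_t-\Delta)\big(\phi^2|h_k|^p\big)\le C|h_k|^p\,\mathbf 1_{\operatorname{supp}\phi}\le Cu_k .
\]
Integrating against $\nu_{w_k}$ over $[-\tau,0]$ gives
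\[
1\le\int\phi^2|h_k|^p\,d\nu_{w_k;-\tau}+C\tau .
\]
For fixed $\tau>0$ the integral tends to zero by Step 3. For small $\tau$ this is impossible.
\end{proof}

\subsection{Point selection near a flat cone}

\begin{proposition}\label{main}
Every normalized static sequence has a subordinate sequence whose limit is a smooth nonflat Ricci-flat ALE manifold.
\end{proposition}

\begin{proof}
Suppose not, and replace the sequence by a subordinate one $z_i$ of least order. By Lemma \ref{tri}, every limit of a sequence subordinate to $z_i$, including $z_i$ itself, is a cone $\RR^4/\Gamma$ with $2\le|\Gamma|\le e^Y$.

Rescale so that $\rho(z_i)=1$ and $t(z_i)=0$. By \eqref{cone} there are points $q_i$ at time $-1$ with $d^*(z_i,q_i)=O(1)$ and $\rho(q_i)\to0$. Let $V_i$ be the $d^*$-ball of radius $1/2$ about $q_i$. Any sequence in $V_i$ along which $\limsup\rho^2R\le0$ is subordinate to $z_i$. So, by Lemma \ref{seen} and \eqref{cone}:
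\begin{itemize}
\item[($*$)] For each $L$ there is $\varepsilon_L>0$ such that, for large $i$, every point of $V_i$ with $\rho^2R\le\varepsilon_L$ is the center of an $L$-neck.
\end{itemize}
Put $L=\max\{L_0,L_1\}$ and $\varepsilon=\varepsilon_L$. Call a point \emph{active} if $\rho^2R>\varepsilon$.

\emph{Step 1: an active point of locally maximal scale.} If $w\in V_i$ is not active, its neck contains a point at the same time with $\rho\le\rho(w)/2$. Start at $q_i$ and repeat this move. The total distance is $O(\rho(q_i))$, and the process stops because $\rho$ is bounded below on a time slice. We obtain active points $p_i$ with $d^*(q_i,p_i)\to0$.

Let $\sigma_i$ be the supremum of $\rho$ over the active points of $V_i$. By Lemma \ref{seen}, $\sigma_i\to0$. Choose $A_i\to\infty$ with $A_i\sigma_i\to0$. As long as there is an active point $w$ with $d^*(p_i,w)\le A_i\rho(p_i)$ and $\rho(w)>2\rho(p_i)$, replace $p_i$ by $w$. The total distance is at most $2A_i\sigma_i$, so this process stays in $V_i$ and stops.

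From now on we rescale so that $\rho(p_i)=1$. The $d^*$-ball $B_i$ of radius $A_i$ about $p_i$ lies in $V_i$, and
\begin{equation}\label{select}
\text{every active point of $B_i$ has $\rho\le2$.}
\end{equation}

\emph{Step 2: positive scalar curvature at a larger scale.} We claim that there are points $w_i$ with
\begin{equation}\label{start}
d^*(p_i,w_i)=O(1),\qquad\rho(w_i)>2,\qquad\liminf R(w_i)>0 .
\end{equation}
Take the chain of Lemma \ref{chain} starting at $p_i$. By Shi's estimates, the restriction of $R$ to $\gamma_i^j$ subconverges uniformly to a continuous function $R^j\ge0$. The function $R^0$ is positive at its later endpoint. If $R^j$ is positive at its earlier endpoint, then $R^{j+1}$ is positive at its later endpoint, by Lemma \ref{harnack}(b).

If no $R^j$ has a zero, the $j$th points of the chain satisfy \eqref{start} for large $j$. Otherwise, the first $R^j$ with a zero takes every small positive value $\delta$. Choose $v_i\in\gamma_i^j$ with $R(v_i)\to\delta$. On $\gamma_i^j$ the radius $\rho$ has positive upper and lower bounds independent of $\delta$. By ($*$), if $\delta$ is small, $v_i$ is the center of a neck long enough to contain a point $w_i$ at the same time with $\rho(w_i)>2$. Lemma \ref{harnack}(b) gives \eqref{start}.

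\emph{Step 3: moving outward.} Let $u=R+\delta_i$, where $\delta_i\to0$ is chosen so that $u\ge0$. By Lemma \ref{harnack}(b), $m_u(w_i)\ge2a$ for some $a>0$ and all large $i$. By \eqref{select}, every point of $B_i$ with $\rho>2$ is the center of an $L$-neck. So for any fixed $k$ and large $i$, we may apply Lemma \ref{out} $k$ times, starting at $w_i$. We reach a point $v^0$, depending on $i$, with
\[
d^*(p_i,v^0)=O(1),\qquad\rho(v^0)\ge2^k,\qquad R(v^0)\ge\Lambda:=ab^k .
\]
For large $i$ we have $R+\Lambda\ge\Lambda/2$ everywhere. Set
\[
F=\rho^{1/2}|\Rc|\,(R+\Lambda)^{\theta-1}.
\]
At an active point of $B_i$, \eqref{select} and $\theta<1/4$ give
\[
F\le C\varepsilon^{\theta-1}\rho^{1/2-2\theta}\le C_2,
\]
where $C_2$ is independent of $i$ and $k$. On the other hand, $|\Rc|\ge R/2$ gives
\[
F(v^0)\ge\tfrac14\rho(v^0)^{1/2}R(v^0)^\theta\ge\tfrac14a^\theta\big(2^{1/2}b^\theta\big)^k .
\]
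By \eqref{theta} we can fix $k$ so that $F(v^0)>C_2$ for large $i$.

\emph{Step 4: point selection for $F$.} Suppose that $v^j\in B_i$ and $F(v^j)>2^jC_2$. Then $v^j$ is not active, so it is the center of an $L$-neck. Lemma \ref{nomax} gives a point $v^{j+1}$ in that neck with $F(v^{j+1})>2^{j+1}C_2$. Since $F\le C\Lambda^{\theta-1}\rho^{-3/2}$, we have
\[
d^*(v^j,v^{j+1})\le C\rho(v^j)\le C'\,2^{-2j/3},
\]
with $C'$ independent of $i$ and $j$. As $A_i\to\infty$, for a large fixed $i$ the points never leave $B_i$, and the process continues forever. But the times $t(v^j)$ are nonincreasing, and $F$ is bounded up to time $t(v^0)$. This is a contradiction.
\end{proof}

\subsection{Proofs of the main results}
A \emph{core} of an ALE manifold is a compact domain whose complement is the end $(S^3/\Gamma)\times(0,\infty)$. By Theorem \ref{pack} below, $\M$ contains at most
\begin{equation}\label{defN}
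N=b_2(\M;\QQ)+\sum_{\substack{p\text{ prime}\\ p\le\pi^2/(2\kappa)}}b_2(\M;\ZZ_p)
\end{equation}
disjoint cores of manifolds as in Lemma \ref{tri}(1).

\begin{proposition}\label{sep}
Let $z_i^1,\dots,z_i^n$ be normalized static sequences with a common time $t_i$, and suppose that
\[
\frac{d^*(z_i^j,z_i^k)}{\rho(z_i^j)+\rho(z_i^k)}\to\infty\quad\text{for }j\ne k.
\]
Then $n\le N$. If no singularity model is a Ricci-flat ALE manifold, and in particular if $\M$ has no intersections, then there is no normalized static sequence.
\end{proposition}

\begin{proof}
Proposition \ref{main} gives, for each $j$, a Ricci-flat ALE singularity model. With Theorem \ref{pack} this proves the last statement.

It also gives embedded cores $\Omega_i^j\subset\M$ and times $s_i^j\le t_i$ such that $\Omega_i^j\times\{s_i^j\}$ lies within $d^*$-distance $O(\rho(z_i^j))$ of $z_i^j$. By Lemma \ref{trap} the same holds for $\Omega_i^j\times\{t_i\}$. So the cores $\Omega_i^1,\dots,\Omega_i^n$ are disjoint for large $i$, and $n\le N$.
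\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
We prove the estimate of Theorem \ref{T1} with $\rho^{-2}$ in place of $|\Rm|$. If it fails, there are times $t_i$ such that for each set $P$ of at most $N$ points at time $t_i$, some point $z$ at that time satisfies
\begin{equation}\label{viol}
\rho(z)^{-2}>i\big(R(z)+i+d^*(z,P)^{-2}\big).
\end{equation}
For $k=1,\dots,N+1$, let $z_i^k$ satisfy \eqref{viol} with $P=\{z_i^1,\dots,z_i^{k-1}\}$, and choose it so that $\rho(z_i^k)$ is at most twice the infimum over all such points. Since $R\ge-C$, each $z_i^k$ is a normalized static sequence.

Enlarging $P$ shrinks the set where \eqref{viol} holds. So for $j<k$ and large $i$ we have $\rho(z_i^j)\le2\rho(z_i^k)$ and $d^*(z_i^j,z_i^k)\ge\sqrt i\,\rho(z_i^k)$. This contradicts Proposition \ref{sep}.

If there is no Ricci-flat ALE singularity model, the same argument with $P$ empty gives $\rho^{-2}\le C(R+C)$. This implies \eqref{HI} and, by Shi's estimates, Theorem \ref{T2}. Conversely, \eqref{HI} gives $|\Rm|\le CR$ on every singularity model, so none is Ricci flat.
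\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $q^1,\dots,q^n$ be distinct orbifold points in the time $-1$ slice of a tangent flow. Consider a point at a small distance $\lambda$ from $q^j$. By pseudolocality and \eqref{upper}, its approximations in the rescaled flows have $\rho$ comparable to $\lambda$. They also have bounded scalar curvature. Both bounds are uniform in $\lambda$.

Let $\lambda_i\to0$ so slowly that these bounds hold on the annuli $\{\lambda_i^2\le d(\cdot,q^j)\le\lambda_i^{1/2}\}$, and that the annuli embed disjointly and almost isometrically in the $i$th flow. Points at distance $\lambda_i$ from $q^j$ then give normalized static sequences $z_i^j$.

Suppose that $d^*(z_i^j,z_i^k)=O(\lambda_i)$ along a subsequence, where $j\ne k$. By Lemma \ref{seen} and the connectedness of $X_{\rm reg}$, the two points are joined in their time slice by a path of length $O(\lambda_i)$ on which $\rho/\lambda_i$ is bounded below. This path is too short to reach the outer boundary of the $j$th annulus. It cannot reach the inner boundary either, where $\rho=O(\lambda_i^2)$. This is a contradiction.

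Hence Proposition \ref{sep} applies. It gives $n\le N$, and $n=0$ if $\M$ has no intersections. In the latter case a tangent flow at a singular point is smooth and not Euclidean. It is therefore nonflat, since $\RR^4$ is the only flat complete shrinking GRS.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
Suppose that $R\le S$ on the slice, and let $C$ be as in Theorem \ref{T1}. Take $n$ points with $|\Rm|>C(S+2)$ and mutual distances greater than $2$. In the rescaled flows, their approximations lie within $d^*$-distance $1$ of the exceptional set $P$.

The unit balls about these points are disjoint and have volume at least $c(S)$ by (K1). They lie in the time slice of the $d^*$-neighborhood of $P$ of radius $2$, which has uniformly bounded volume \cite[Theorem 9.8]{B1}. Hence $n$ is bounded, and the set $\{|\Rm|>C(S+2)\}$ is relatively compact.
\end{proof}

\section{Counting disjoint Ricci-flat ALE $4$-manifolds}\label{S3}

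\subsection{Statement of the bound}
In \cite[\S3]{CFSZ} it is shown that a fixed Ricci-flat ALE manifold has only boundedly many disjoint copies in a closed $4$-manifold. We need a count which allows the ALE manifolds to differ. The proof is theirs, rephrased in terms of intersection forms.

\begin{theorem}\label{pack}
Let $\Omega^1,\dots,\Omega^n\subset\M$ be disjoint embedded cores of nonflat Ricci-flat ALE $4$-manifolds whose groups at infinity have order at most $Q$. Then
\[
n\le b_2(\M;\QQ)+\sum_{p\text{ prime},\ p\le Q}b_2(\M;\ZZ_p).
\]
If $\M$ has no intersections, then $n=0$.
\end{theorem}

\subsection{The intersection form of a core}

\begin{lemma}\label{form}
Let $\Omega$ be a core of an oriented nonflat Ricci-flat ALE $4$-manifold, with $\pd\Omega=S^3/\Gamma$. Then $\pi_1(\Omega)$ is finite. The intersection form on $H_2(\Omega;\KK)$ is nonzero for $\KK=\QQ$, or for $\KK=\ZZ_p$ with $p$ a prime dividing $|\Gamma|$.
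\end{lemma}

\begin{proof}
The map $\Gamma\to\pi_1(\Omega)$ is onto. Otherwise the universal cover of the ALE manifold would have at least two ends, so it would split off a line and be flat. Thus $\pi_1(\Omega)$ is finite and $H_1(\Omega,\pd\Omega;\KK)=0$. By duality, $H_3(\Omega;\KK)=0$ for every field $\KK$.

Suppose that all the stated forms vanish. Equivalently, the maps $H_2(\Omega;\KK)\to H_2(\Omega,\pd\Omega;\KK)$ are zero. Since $H_2(\pd\Omega;\QQ)=0$, we get $b_2(\Omega;\QQ)=0$ and $\chi(\Omega)=1$. Consequently $b_2(\Omega;\ZZ_p)=b_1(\Omega;\ZZ_p)$. For $p$ dividing $|\Gamma|$ the sequence
\[
0\to H_2(\Omega,\pd\Omega;\ZZ_p)\to H_1(\pd\Omega;\ZZ_p)\to H_1(\Omega;\ZZ_p)\to0
\]
is exact. Its outer terms have equal dimension by duality, so $H_1(\pd\Omega;\ZZ_p)$ has even dimension.

By the classification of spherical space forms \cite[\S6.2]{Or}, $H_1(S^3/\Gamma;\ZZ)$ is cyclic unless $\Gamma$ is the product of a binary dihedral group of order $8k$ and a cyclic group of odd order $m$. In that case it is $\ZZ_2\oplus\ZZ_{2m}$. The group $\Gamma$ is nontrivial by volume comparison. So the parity condition leaves only the binary icosahedral group and the binary dihedral groups of order $8k$.

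A Ricci-flat ALE manifold with one of these groups has $b_2(\Omega;\QQ)\ge1$. This is \cite[Lemma 6.5]{Z}, from an argument of Bamler; see also \cite[\S3.3]{CFSZ}. We have reached a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{pack}}
Assign to each core a field given by Lemma \ref{form}. For the cores $\Omega^j$ assigned to a fixed field $\KK$, choose $\alpha_j,\beta_j\in H_2(\Omega^j;\KK)$ with $\alpha_j\cdot\beta_j\ne0$. Disjointness gives $\alpha_j\cdot\beta_k=0$ in $\M$ for $j\ne k$. So the $\alpha_j$ are linearly independent in $H_2(\M;\KK)$. Summing over the fields proves the bound.

Finally, let $\M'$ be a covering space of $\M$ whose intersection forms all vanish, and suppose that $\M$ contains a core $\Omega$. Since $\pi_1(\Omega)$ is finite, a component $\Omega'$ of its preimage in $\M'$ is a finite cover of $\Omega$. It is therefore again a core of a nonflat Ricci-flat ALE manifold. Intersection numbers in $\Omega'$ can be computed in $\M'$, so they all vanish. This contradicts Lemma \ref{form}. \qed

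\end{document}
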